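# On the well-posedness of the Vlasov–Maxwell system with grazing reflections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and stability for the three-dimensional relativistic Vlasov–Maxwell system in a smooth bounded domain with a perfectly conducting, specularly reflecting wall. The data are smooth, compatible and of arbitrary size. They need not vanish or be flat where particles graze the wall, provided that these particles are pressed against it. The proof identifies the states before and after a reflection, and converts the mismatch between the reflection times of neighbouring particles into a time shift. The resulting estimates are independent of the number of reflections and lose no derivative.

## 1 Introduction

The relativistic Vlasov–Maxwell system is the basic model of a collisionless plasma. In the whole space its local theory is classical, see [1], and global regularity has recently been announced [2]. In a bounded three-dimensional vessel with a reflecting wall, weak solutions have been known since 1993 [3]. To our knowledge, it has remained open whether a plasma in full contact with such a wall has a unique regular evolution, even for a short time. The obstacle is the *grazing set* of particles that move tangentially to the wall. Singularities can form there [4], and nearby particles are reflected arbitrarily often in unit time.

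Existing results keep the plasma away from the wall [5], or add Landau collisions and stay near equilibrium [6]. The closest work is that of Cao and Kim [7], who treat the half-space under a sign condition on the normal force. For specular reflection, they require the gradient of the initial distribution to vanish like $e^{-C/\sqrt\alpha}$, where $\alpha$ measures the distance to the grazing set. Flatness or vanishing conditions also appear in the electrostatic theory [8,9]. For prescribed forces, derivatives of reflected trajectories are estimated in [10,11]. In energy norms, however, Maxwell's equations do not give back a derivative that is lost in the transport equation.

Our starting point is an idea of Biemond, Postoyan, Heemels and van de Wouw [12] from hybrid control. Neighbouring hybrid solutions jump at different times, so their Euclidean distance shows peaks. In [12], a state is regarded as equal to its image under the jump map, and closeness in this sense is converted into Euclidean closeness at slightly shifted times. That argument needs transversal jumps that are separated in time, and both properties degenerate at the grazing set. We give an infinitesimal version that holds uniformly up to this set. It yields local well-posedness in bounded domains, with no flatness, smallness or symmetry assumption.

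We also borrow the velocity lemma of [4,8], the parabolic model of glancing motion [13], conormal norms [14,15] and Alinhac's good unknown [16].

## 2 Plasma model and solution concept

Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary, outward normal $n$ and shape operator $S=dn$, so that $S\ge0$ if $\Omega$ is convex. Let $z(x)=\operatorname{dist}(x,\partial\Omega)$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\hat v=v/\langle v\rangle$. A function of $(x,v)$ is *specular* if, for $x\in\partial\Omega$, it is invariant under $v\mapsto v-2(v\cdot n)n$. The grazing set is
$$\Gamma=\{(x,v):x\in\partial\Omega,\ v\cdot n=0\}.$$

We study the Vlasov equation
$$\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=0,\qquad f\text{ specular},\tag{1}$$
coupled through $\rho=\int f\,dv$ and $j=\int\hat vf\,dv$ to
$$\begin{gathered}\partial_tE-\operatorname{curl}B=-j,\qquad \partial_tB+\operatorname{curl}E=0,\qquad \operatorname{div}E=\rho,\qquad\operatorname{div}B=0,\\ E\times n=0\ \text{ and }\ B\cdot n=0\ \text{ on }\partial\Omega.\end{gathered}\tag{2}$$
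We write $F=(E,B)$. A *trajectory* flows according to $\dot x=\hat v$, $\dot v=E+\hat v\times B$, and its momentum is reflected at the wall.

Given data $(f_0,F_0)$, the equations determine the formal time derivatives at $t=0$:
$$\begin{gathered}f_{i+1}=-\hat v\cdot\nabla_xf_i-\sum_{l=0}^i\binom il(E_l+\hat v\times B_l)\cdot\nabla_vf_{i-l},\\ E_{i+1}=\operatorname{curl}B_i-\int\hat vf_i\,dv,\qquad B_{i+1}=-\operatorname{curl}E_i.\end{gathered}\tag{3}$$
Our conditions on the data are the following.

**(A1)** $f_0\in C_c^\infty(\bar\Omega\times\mathbb R^3)$ and $F_0\in C^\infty(\bar\Omega)$, with $\operatorname{div}E_0=\int f_0\,dv$, $\operatorname{div}B_0=0$, and $B_0\cdot n=0$ on $\partial\Omega$.

**(A2)** For $0\le i\le8$, $f_i$ is specular and $E_i\times n=0$ on $\partial\Omega$.

**(A3)** $\langle v\rangle E_0\cdot n+(v\times B_0)\cdot n+v\cdot Sv>0$ on $\Gamma\cap\operatorname{supp}f_0$.

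**Definition 1.** A pair $(f,F)$ is a *strong solution* on $[0,T]$ if

(i) $f$ is continuous and compactly supported on $[0,T]\times\bar\Omega\times\mathbb R^3$, with first derivatives in $L^1$;

(ii) $F$ is Lipschitz on $[0,T]\times\bar\Omega$;

(iii) the equations in (1)–(2) hold almost everywhere, and the boundary conditions hold pointwise. □

In a collar $z<z_0$, write $x=y-zn(y)$ with $y\in\partial\Omega$. Fix a smooth cutoff $\chi(z)$ that equals one for $z\le z_0/3$ and zero for $z\ge2z_0/3$. Fix also finitely many smooth vector fields $X_i$ that span the tangent planes of $\partial\Omega$.

**Definition 2.** Let $X^\alpha$ denote a product of $|\alpha|$ of the *conormal fields* $\partial_t$, $\chi X_i$, $\chi z\partial_z$ and $(1-\chi)\partial_{x_i}$. We set
$$\|h(t)\|_{l,q}=\sum_{|\alpha|\le l}\|X^\alpha h(t)\|_{L^q(\Omega)},$$
$$[G]_T=\operatorname*{ess\,sup}_{t\le T}\big(\|G\|_{7,2}+\|\nabla_xG\|_{6,2}+\|G\|_{4,\infty}+\|\nabla_xG\|_{3,\infty}\big).\qquad\square$$

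## 3 Well-posedness in the presence of grazing particles

We first consider (1) for prescribed fields near the reference field $\bar F=(\bar E,\bar B)$ given by
$$\bar E=\sum_{i=0}^8\frac{t^i}{i!}E_i,\qquad\bar B=B_0-\int_0^t\operatorname{curl}\bar E\,ds.$$

**Theorem 1.** *Let (A1)–(A3) hold. There exist $T_0\in(0,1]$ and $C>0$, depending only on $\Omega$ and the data, with the following property. Let $T\le T_0$, and let $G\in C^\infty((-\infty,T]\times\bar\Omega)$ vanish for $t\le0$ and satisfy $[G]_T\le1$. Then transport of $f_0$ along the trajectories of $F=\bar F+G$ defines a solution $f$ of (1) on $[0,T]$ such that:*

*(i) $f$ is $C^8$ off $\Gamma$, vanishes for $|v|\ge C$, and satisfies $\partial_t^if(0)=f_i$ for $i\le8$;*

*(ii) $|f|+|\partial_tf|+|\nabla_vf|+\sqrt z\,|\nabla_xf|\le C$, and for $x$ in a compact subset of $\Omega$ the derivatives of $f$ up to order four are bounded independently of $G$;*

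*(iii) $\|(\rho,j)(t)\|_{7,2}+\|(\rho,j)(t)\|_{4,\infty}\le C$ for $t\in[0,T]$.* □

Condition (A2) is the usual compatibility condition for a hyperbolic boundary problem. It is necessary for a solution to be $C^8$ up to the wall at $t=0$, and it does not force $f_0$ or its gradient to vanish on $\Gamma$. Condition (A3) says that the Lorentz and centrifugal forces together press grazing particles against the wall. It replaces the transversality conditions of [12]. For instance, it holds if $\Omega$ is convex and $E_0\cdot n>|B_0|$ on $\partial\Omega$.

A bouncing ball shows the mechanism. If $\ddot z=-1$ and the ball leaves the floor with speed $u$, its velocity after $k$ bounces is $w=(2k+1)u-t$. The sensitivity $\partial w/\partial u\approx t/u$ is unbounded as $u\to0$. Now compare neighbouring balls along the scaling field $D=2z\partial_z+w\partial_w$, which respects the reflection. The motion is generated by $L=w\partial_z-\partial_w$, and $[D,L]=-L$. Hence the error in this comparison is a displacement along the motion, that is, a time shift. Lemma 2 in the appendix is the corresponding statement for (1).

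Item (iii) gives the sources as many conormal derivatives as the field. This allows us to close the nonlinear problem and obtain the main result.

**Theorem 2.** *Let (A1)–(A3) hold. There exists $T>0$ such that (1)–(2) has exactly one strong solution $(f,F)$ on $[0,T]$ with data $(f_0,F_0)$. It is $C^3$ for $x\in\Omega$, and $\partial_tf$, $\nabla_vf$ and $\sqrt z\,\nabla_xf$ are bounded. Moreover, every strong solution $(\tilde f,\tilde F)$ on $[0,T]$, with any initial data, satisfies*
$$\|(\tilde f-f)(t)\|_{L^2}^2+\|(\tilde F-F)(t)\|_{L^2}^2\le e^{Ct}\big(\|\tilde f(0)-f_0\|_{L^2}^2+\|\tilde F(0)-F_0\|_{L^2}^2\big),\tag{4}$$
*where $C$ depends only on $\|\nabla_vf\|_\infty$ and on a bound for $|v|$ on the two supports.* □

## 4 Example

We construct admissible data that are not flat, in an arbitrary smooth bounded domain. Let $\mu\in C^\infty(\mathbb R)$ vanish on $[2,\infty)$ and satisfy $\mu'<0$ on $(-\infty,2)$. The function $q(s)=\int\mu(\langle v\rangle+s)\,dv$ is smooth, nonincreasing, and positive for $s<1$. For $\Lambda>0$, the method of sub- and supersolutions gives a smooth $\phi\ge0$ with
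$$-\Delta\phi=\Lambda q(\phi),\qquad\phi|_{\partial\Omega}=0.$$
Then $f^\star=\Lambda\mu(\langle v\rangle+\phi)$, $E^\star=-\nabla\phi$, $B^\star=0$ is a stationary solution of (1)–(2), supported in $|v|^2\le3$.

Put $r^2=3/(\Lambda q(1/2))$. For large $\Lambda$, each boundary point is touched by an interior ball of radius $r$, with centre $x_c$ say. In this ball, $\frac12(1-|x-x_c|^2/r^2)$ is a subsolution. The comparison principle gives $E^\star\cdot n\ge1/r$. Hence (A3) holds once $1/r>3\max|S|$. If $\Omega$ is convex, Hopf's lemma gives (A3) for every $\Lambda>0$.

Let $\zeta$ be smooth, positive in $\Omega$ and equal to $z$ near the wall. Take any smooth vector fields $h_1,h_2$, and any smooth $\vartheta(x,v)$ that is odd in $v$ with $|\zeta^9\vartheta|\le1$. Set
$$f_0=(1+\zeta^9\vartheta)f^\star,\qquad E_0=E^\star+\operatorname{curl}(\zeta^{10}h_1),\qquad B_0=\operatorname{curl}(\zeta^{10}h_2).$$
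Conditions (A1) and (A3) persist. By (3), the pair $(f_i,F_i)$ differs from its stationary counterpart by a smooth multiple of $\zeta^{9-i}$, so (A2) holds too. Theorem 2 therefore applies to these arbitrarily large electromagnetic perturbations. At every point of $\Gamma$ with $|v|^2<3$ we have $\nabla_xf_0=\Lambda\mu'(\langle v\rangle)\nabla\phi\ne0$, so a vanishing condition like that of [7] fails.

Theorem 2 thus gives a local theory for a plasma that fills a reflecting vessel, including non-convex vessels such as a solid torus. It asks for smoother data than [7], and for bounded momenta. We leave open whether these solutions are global, and what happens when (A3) fails.

## Appendix A. Proofs of Theorems 1 and 2

In Lemmas 1–3 and the proof of Theorem 1, $F=\bar F+G$ is as in that theorem. Constants depend only on $\Omega$ and the data. In particular, $|F|+|\nabla_{t,x}F|\le C$.

In the collar, write $v=p-\omega n(y)$ with $p\perp n(y)$, and put $\eta=(y,p)\in\Gamma$. A reflection fixes $\eta$ and reverses $\omega$. Between reflections, $\dot y=(I-zS)^{-1}p/\langle v\rangle$, and
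$$\dot z=\frac\omega{\langle v\rangle},\qquad\dot\omega=-\frac A{\langle v\rangle}-\frac{\omega^2E\cdot n}{\langle v\rangle(\langle v\rangle+\langle p\rangle)},\tag{5}$$
where
$$A(t,\eta,z)=\langle p\rangle E\cdot n+(p\times B)\cdot n+p\cdot S(I-zS)^{-1}p.$$

By (A3), the set $\Gamma\cap\operatorname{supp}f_0$ has a bounded open neighbourhood $O$ in $\Gamma$ with $A(0,\eta,0)>0$ on $\bar O$. Choose a cutoff $\chi_0(\eta,z)$ that equals one near $\bar O\times\{0\}$ and has compact support in $\{z<z_0/3,\ A(0,\eta,z)>0\}$. For small $T_0$, we have $A\ge1/C$ on this support for all $t\in[0,T]$.

We rescale the normal momentum by
$$\sigma=\tfrac12\chi_0\log A,\qquad w=e^{-\sigma}\omega,\qquad\xi=p-wn,\qquad u=(w^2+2z)^{1/2}.$$
Outside the collar, put $\sigma=0$, $\xi=v$ and $u=\infty$. Since $\sigma$ does not depend on $\omega$, the map $v\mapsto\xi$ is a diffeomorphism that commutes with reflection, and $dv=e^\sigma d\xi$.

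Let $P_i$ be finitely many smooth vector fields that span the tangent spaces of $\Gamma$, acting on $\eta$. In the coordinates $(t,\eta,z,w)$, define
$$D=2z\partial_z+w\partial_w,\qquad N=u^2\partial_w,\qquad L=w\partial_z-\partial_w,\qquad W=w\partial_w.$$
We multiply $P_i,D,N,L,W$ by $\chi$ without changing their names. Where $\chi=1$,
$$u^2\partial_w=wD-2zL,\qquad u^2\partial_z=D+wL,\qquad W=\frac{w^2}{u^2}D-\frac{2zw}{u^2}L.\tag{6}$$
We use the two families
$$\mathcal Z=\{\partial_t,\ P_i,\ D,\ N,\ (1-\chi)\partial_{x_i},\ (1-\chi)\partial_{\xi_i}\},\qquad\mathcal Y=\mathcal Z\cup\{L,W\}.$$
The fields in $\mathcal Z$ are tangent to the wall, and they span all directions where $z>0$. Those in $\mathcal Y$ span all directions off $\Gamma$. A product of $|\alpha|$ fields from $\mathcal Z$ is denoted by $Z^\alpha$.

By a *coefficient* we mean a fixed smooth function of $(x,\xi)$ and of the value $F(t,x)$. An example is $\sigma$. In the new variables, the derivative along trajectories is
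$$\mathcal T=\mathcal T_0-(\mathcal T_0\sigma)W.\tag{7}$$
Here $\mathcal T_0$ has components $(1,\dot\eta,\dot z,e^{-\sigma}\dot\omega)$ in the collar and is the operator in (1) elsewhere. Its components are coefficients.

**Lemma 1.** *One can choose $T_0,u_0,R>0$ such that the following statements hold for*
$$\mathcal N=\{\eta\in O,\ u<u_0\}\ \subset\ Q=\{|\xi|<R\}\setminus\{u\le u_0,\ \eta\notin O\}.$$

*(a) On $\mathcal N$ we have $\chi=1$ and*
$$\mathcal T=\partial_t+\sum_ib_iP_i+aL+cW,\tag{8}$$
*where $a$, $b_i$ and $c+\mathcal T_0\sigma$ are coefficients, $a\ge1/C$, and $|c|u_0\le a/2$.*

*(b) On $Q$ we have $\mathcal T_0=\sum_{Y\in\mathcal Y}c_YY$ with coefficients $c_Y$. The function $\bar u=\min(u,u_0)$ satisfies $|\mathcal T\bar u|\le C\bar u$ there.*

*(c) There is a bounded, relatively open set $U\supset\operatorname{supp}f_0$ such that each trajectory from $U\setminus\Gamma$ exists on $[0,T]$, stays in $Q\setminus\Gamma$ and has finitely many reflections. Transport $f_0$ along these trajectories and set $f=0$ elsewhere off $\Gamma$. Then $f$ solves (1) and satisfies item (i) of Theorem 1.* □

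**Proof.** Take $u_0$ so small that $\chi_0=1$ on $\mathcal N$. There $A=e^{2\sigma}$, so (5) and (7) give (8) with $a=e^\sigma/\langle v\rangle$. The bounds on $a$ and $c$ persist when $u_0$ is decreased. This proves (a).

Since $\mathcal Y$ spans all directions where $u\ge u_0/2$, a partition of unity in $u$ gives the representation in (b). On $\mathcal N$ we have $Lu=0$, so $\mathcal T(u^2)=2cw^2$. This proves (b).

For (c), define
$$d=\min\{z_0/3,\ z+|\omega|+\operatorname{dist}(\eta,\Gamma\setminus O)\}$$
in the collar, and $d=z_0/3$ elsewhere. This function is continuous, specular and positive on $\operatorname{supp}f_0$. Choose $R_0,\delta>0$ such that $U=\{|v|<R_0,\ d>2\delta\}$ contains this support.

Along trajectories from $U$, both $|v|$ and $d$ are continuous and vary at a bounded rate. For small $T_0$, we thus have $|v|\le R_0+1$ and $d\ge\delta$. Decrease $u_0$ so that $u\le u_0$ implies $z+|\omega|<\delta$, and take $R$ large. Then these trajectories stay in $Q$.

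The function $\bar u$ is unchanged by reflections. Hence (b) gives
$$e^{-Ct}\bar u(0)\le\bar u(t)\le e^{Ct}\bar u(0).\tag{9}$$
Every reflection is therefore transversal, with $|\omega|\ge\bar u(0)/C$. Between two reflections, either $\omega$ passes through zero or the particle leaves the collar. This takes time at least $\bar u(0)/C$. So the trajectory exists on $[0,T]$ and has finitely many reflections.

It remains to prove regularity. Off $\Gamma$, the set covered by these trajectories is relatively open, by transversality. The part covered by trajectories from $\operatorname{supp}f_0$ is relatively closed, by (9). It therefore suffices to work in the first set.

Let $\bar f=\sum_{i\le9}t^if_i/i!$. By (3) and (A2), its residual in the Vlasov equation and its defect in the specular condition are smooth and $O(t^9)$. Their extensions by zero to $t<0$ are $C^8$. Up to signs, $f-\bar f$ is the integral of the extended residual along the backward trajectory, plus the sum of the extended defects at its reflections. Continue this trajectory to a slightly negative time that is not a reflection time. Its finitely many transversal reflections depend smoothly on the end point. Hence $f-\bar f$, extended by zero to $t<0$, is $C^8$. This proves (c). □

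Put $g(t,x,\xi)=f(t,x,v)$, so that $\mathcal Tg=0$. Pointwise estimates below are on $Q\setminus\Gamma$. Elsewhere off $\Gamma$, the function $g$ and its derivatives vanish.

The next lemma exchanges a displacement along a bounce for a time shift and other displacements that respect reflection.

**Lemma 2.** *Every $C^1$ function $h$ satisfies*
$$\sum_{Y\in\mathcal Y}|Yh|\le C\Big(|\mathcal Th|+\sum_{Z\in\mathcal Z}|Zh|\Big).\qquad\square$$

**Proof.** We distinguish three cases.

**Case 1: $u<u_0$.** By (6) and (8),
$$\Big(a-\frac{2czw}{u^2}\Big)L=\mathcal T-\partial_t-\sum_ib_iP_i-\frac{cw^2}{u^2}D.$$
Since $|2zw|/u^2\le u$, the factor on the left is at least $a/2$. This bounds $Lh$, and (6) then bounds $Wh$.

**Case 2: $u\ge u_0$ and $z\le u_0^2/4$.** The fields $\partial_t,P_i,N$ control all derivatives except $\partial_z$. Here $|w|\ge u_0/\sqrt2$, so the $\partial_z$-component $e^\sigma w/\langle v\rangle$ of $\mathcal T$ is bounded away from zero. We can therefore solve for $\partial_zh$.

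**Case 3: $z\ge u_0^2/4$.** Here $\mathcal Z$ spans all directions, uniformly for $|\xi|\le R$. □

We measure derivatives by the pointwise quantities
$$\mathsf F_l=1+\sum_{|\beta|\le l}|X^\beta F|+\sum_{|\beta|\le l-1}|X^\beta\nabla_xF|,\qquad\mathsf Z_l=\sum_{|\alpha|\le l}|Z^\alpha g|,$$
$$\mathsf Y_l=|g|+\sum_{Y\in\mathcal Y}\sum_{|\alpha|\le l-1}|YZ^\alpha g|,\qquad\mathsf R_l=\sum_{\substack{1\le i,k\le l\\ i+k\le l+2}}\mathsf F_i\mathsf Y_k.$$
By assumption, $\mathsf F_4\le C$ and $\|\mathsf F_7(t)\|_{L^2(\Omega)}\le C$. The last term of (7) contains a derivative of $F$. To avoid losing it, we use the good unknowns
$$g_\alpha=Z^\alpha g-(Z^\alpha\sigma)Wg\qquad(|\alpha|\ge1).$$

**Lemma 3.** *Let $1\le|\alpha|=l\le7$. Then $|Z^\alpha g|$ and $|g_\alpha|$ are specular, and*
$$|\mathcal TZ^\alpha g|\le C(\mathsf R_l+\mathsf F_{l+1}\mathsf Y_1)\quad\text{if }l\le6,\tag{10}$$
$$|\mathcal Tg_\alpha|\le C(\mathsf R_l+\mathsf F_l|\nabla_\xi g|).\tag{11}$$
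□

**Proof.** On the wall, each field in $\mathcal Z$ restricts to $\partial_t$, $P_i$, $w\partial_w$, $w^2\partial_w$ or zero. It therefore preserves or reverses parity in $w$. The functions $g$, $\sigma$ and $Wg$ are even there. So $Z^\alpha g$ and $(Z^\alpha\sigma)Wg$ are both even or both odd, which proves the first claim.

Where $\chi=1$, direct computation gives
$$[D,L]=-L,\quad[D,W]=0,\quad[D,N]=N,\quad[N,L]=D+wL,\quad[N,W]=N-2wW.$$
The fields $\partial_t,P_i$ commute with $D,N,L,W$, and $[P_i,P_k]$ is a smooth combination of the $P$'s. Away from the wall, $\mathcal Z$ spans all directions. Consequently, for $Z\in\mathcal Z$ and $Y\in\mathcal Y$, the bracket $[Z,Y]$ is a smooth combination of fields in $\mathcal Y$. By induction and the Leibniz rule,
$$Z^\alpha(bYh)=bYZ^\alpha h+(Z^\alpha b)Yh+\sum\theta\,(Z^\beta b)\,Y'Z^\gamma h.\tag{12}$$
In the sum, $Y'\in\mathcal Y$, the functions $\theta$ are fixed and smooth, $|\beta|+|\gamma|\le l$, and $|\beta|,|\gamma|\le l-1$.

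On functions of $(t,x)$, each $Z\in\mathcal Z$ acts as a smooth combination of conormal fields, while $W$ acts as zero. In a product of derivatives of $F$ of total order at most seven, at most one factor has order above four. Hence, for any coefficient $b$, the chain rule gives
$$\begin{aligned}|Z^\beta b|+|WZ^\beta b|&\le C\mathsf F_{|\beta|}&&(|\beta|\le7),\\ |YZ^\beta b|+|Z^\beta\mathcal T_0\sigma|&\le C\mathsf F_{|\beta|+1}&&(|\beta|\le6).\end{aligned}\tag{13}$$

Apply $Z^\alpha$ to $\mathcal Tg=0$, and use (7), Lemma 1(b), (12) and (13). We obtain
$$\mathcal TZ^\alpha g=(Z^\alpha\mathcal T_0\sigma)Wg+O(\mathsf R_l),\tag{14}$$
which implies (10).

Next use (12) with $h=\sigma$. It bounds $[Z^\alpha,\mathcal T_0]\sigma$ by products $\mathsf F_i\mathsf F_k$ with $i,k\le l$ and $i+k\le8$. One factor in each product is bounded. Together with the bound on $WZ^\alpha\sigma$ in (13), this gives
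$$Z^\alpha\mathcal T_0\sigma=\mathcal TZ^\alpha\sigma+O(\mathsf F_l).$$
The leading term of (14) therefore cancels in $\mathcal Tg_\alpha$, and
$$\mathcal Tg_\alpha=-(Z^\alpha\sigma)\,\mathcal TWg+O(\mathsf R_l).$$
Finally, $\mathcal TWg=[\mathcal T,W]g$. The only bracket not yet computed is $[L,W]=-L-2\partial_w$, where $\chi=1$. Hence $|\mathcal TWg|\le C(\mathsf Y_1+|\nabla_\xi g|)$, and (11) follows. □

The last lemma concerns Maxwell's equations. We use two standard facts, see [17]. First, the Maxwell operator with $E\times n=0$ is skew-adjoint on $L^2(\Omega)^6$. Second, an $L^2$ vector field belongs to $H^{k+1}(\Omega)$ if its divergence and curl belong to $H^k(\Omega)$ and its tangential or its normal trace vanishes.

**Lemma 4.** *Consider functions on $(-\infty,T]\times\Omega$ that vanish for $t\le0$, where $0\le T\le1$.*

*(a) For small $\epsilon>0$ there is a linear operator $J_\epsilon$ such that $J_\epsilon G$ is smooth on $(-\infty,T+\epsilon]\times\bar\Omega$, and $J_\epsilon G(t)$ depends only on $G$ before time $t-\epsilon$. It satisfies*
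$$[J_\epsilon G]_{T+\epsilon}\le C_0[G]_T,\qquad|J_\epsilon G-G|\le C_0\epsilon[G]_T.$$

*(b) Let $\rho',j'$ be $C^7$, with $\partial_t\rho'+\operatorname{div}j'=0$ and $\|(\rho',j')\|_{7,2}+\|(\rho',j')\|_{4,\infty}\le M$ for $t\le T$. Then the solution $G$ of (2) with these sources and zero initial data satisfies $[G]_T\le CMT$.*

*The constants depend only on $\Omega$.* □

**Proof.** (a) Localise by a partition of unity. In a boundary chart $(y,z)$, set
$$J_\epsilon G(t,y,z)=\int G(t-\epsilon t',\,y-\epsilon y',\,z+\epsilon z')\,\psi(t',y',z')\,dt'dy'dz',$$
where $\psi$ is a smooth probability density supported in $(1,2)\times(-1,1)^2\times(1,2)$. Use the same formula in Cartesian coordinates for the interior piece.

This operator commutes with coordinate derivatives. In a boundary chart, the conormal norms are equivalent to those built from $z^k\partial_z^k\partial_y^\beta\partial_t^i$. Since $z\le z+\epsilon z'$, the first bound follows. In the same way, $J_\epsilon$ is uniformly bounded for the norm $\sup_t\|\cdot\|_{7,2}$. The second bound holds because $[G]_T$ controls the Lipschitz constant of $G$.

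(b) Write $G=(E',B')$. Suppose first that $j'$ is smooth up to the wall. The first standard fact gives all time derivatives of $G$ in $L^2$. The second then shows that $G$ is smooth.

For a spatial conormal field $X$, let $\ell_X$ and $\tilde\ell_X$ be its Lie derivatives on one-forms and two-forms, both identified with vector fields. For $X=\partial_t$, let both equal $\partial_t$. Each differs from $X$ by a term of order zero. Moreover, $\operatorname{curl}\ell_X=\tilde\ell_X\operatorname{curl}$, and $\ell_X$ preserves the condition $E'\times n=0$. For products of these operators we find
$$\begin{aligned}\partial_t\ell^\alpha E'-\operatorname{curl}\ell^\alpha B'&=-\tilde\ell^\alpha j'+(\ell^\alpha-\tilde\ell^\alpha)\partial_tE',\\ \partial_t\ell^\alpha B'+\operatorname{curl}\ell^\alpha E'&=(\ell^\alpha-\tilde\ell^\alpha)\partial_tB'.\end{aligned}$$
The right-hand sides contain at most $|\alpha|$ conormal derivatives. The energy identity has no boundary term. Summation over $|\alpha|\le7$ and Gronwall's inequality give
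$$\|G(t)\|_{7,2}\le CT\sup_{s\le T}\|j'(s)\|_{7,2}.$$
For general $j'$, apply this to $J_\epsilon j'$ and let $\epsilon\to0$. The solutions converge in $C([0,T];L^2)$, so $\|G\|_{7,2}\le CMT$.

The continuity equation gives $\operatorname{div}E'=\rho'$. The divergence, curl and tangential derivatives of a vector field determine its normal derivative. Hence (2) implies
$$\|\nabla_xG\|_{l,q}\le C\big(\|G\|_{l+1,q}+\|(\rho',j')\|_{l,q}\big).\tag{15}$$
Integration in time gives $\|(\rho',j')\|_{6,2}+\|(\rho',j')\|_{3,\infty}\le CMT$. Thus (15) yields $\|\nabla_xG\|_{6,2}\le CMT$.

The embeddings $H^1_z(H^2_y)\subset L^\infty$ in the collar and $H^2\subset L^\infty$ in the interior now give
$$\|G\|_{4,\infty}\le C(\|G\|_{6,2}+\|\nabla_xG\|_{6,2})\le CMT.$$
A second use of (15) bounds $\|\nabla_xG\|_{3,\infty}$. □

**Proof of Theorem 1.** Item (i) is part of Lemma 1. By Lemma 3, the quantities $|Z^\alpha g|$ and $|g_\alpha|$ do not jump at reflections. We may therefore apply Gronwall's inequality along a whole trajectory, however many reflections it has. The initial values of these quantities are determined by (3) and are bounded.

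**Step 1: three derivatives.** Lemma 2 and (10) give
$$\mathsf Y_1\le C\mathsf Z_1,\qquad\mathsf Y_l\le C(\mathsf Z_l+\mathsf R_{l-1}+\mathsf F_l\mathsf Y_1)\quad(2\le l\le7).\tag{16}$$
Since $\mathsf F_4\le C$, induction gives $\mathsf Y_l\le C\mathsf Z_l$ for $l\le4$. For $|\alpha|\le3$, estimate (10) then reads $|\mathcal TZ^\alpha g|\le C\mathsf Z_3$. Hence $\mathsf Y_3\le C$.

**Step 2: the momentum gradient.** Fix $\kappa>0$ and put
$$m(t)=\sup\frac{|Dg(t)|}{\bar u+\kappa},\qquad H=(1+m(t))(\bar u+\kappa).$$
By Step 1, $m$ is bounded for fixed $\kappa$. Since $g(0)$ is smooth, $|Dg(0)|\le C\bar u$. Thus $m(0)\le C$ independently of $\kappa$. On $\mathcal N$, identity (6) gives
$$|Wg|\le|Dg|+u|Lg|\le CH.$$

Fix $t$, $\eta\in O$ and $u\in(0,u_0)$. Consider the integral curve of $L$ given by
$$s\mapsto(z,w)=(us-s^2/2,\ u-s),\qquad0\le s\le2u.$$
It lies in $\mathcal N$, and $H$ is constant on it. Its end points are related by reflection, so $g$ takes the same value at both. By Rolle's theorem, $Lg$ vanishes somewhere on this loop.

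Equation (8) gives
$$Lg=-r-a^{-1}cWg,\qquad r=a^{-1}\Big(\partial_t+\sum_ib_iP_i\Big)g.$$
So $|r|\le CH$ at the zero of $Lg$. Also $|Lr|\le C\mathsf Y_2\le C$, so $r$ varies by at most $Cu$ on the loop. These loops cover $\mathcal N\setminus\Gamma$. We conclude that $|Lg|\le CH$ there.

Commuting $D$ with (8) gives
$$\mathcal TDg=-\sum_i(Db_i)P_ig+(a-Da)Lg-(Dc)Wg.$$
Each $b_i$ is Lipschitz, so $|Db_i|\le C(z+|w|)\le Cu$. By (13), $Da$ and $Dc$ are bounded. Thus $|\mathcal TDg|\le CH$ on $\mathcal N$. Where $\bar u=u_0$, the same bound follows from Step 1. Using $|\mathcal T\bar u|\le C\bar u$ and integrating along trajectories, we obtain
$$m(t)\le C+C\int_0^t(1+m(s))\,ds.$$
Hence $m\le C$ uniformly in $\kappa$, and $|Dg|\le C\bar u$.

By (6), $|\partial_wg|\le C$ and $|\partial_zg|\le C/u$ on $\mathcal N$. All other first derivatives were bounded in Step 1. The change of variables is uniformly bi-Lipschitz and $u\ge\sqrt z$. This proves the first estimate in (ii).

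**Step 3: four derivatives.** For $l\le7$, put $\Psi_l=|g|+\sum_{1\le|\alpha|\le l}|g_\alpha|$. Since $Wg$ is bounded, (13) gives $\mathsf Z_l\le\Psi_l+C\mathsf F_l$. For $1\le|\alpha|\le4$, estimate (11) and Steps 1–2 yield
$$|\mathcal Tg_\alpha|\le C(1+\Psi_4).$$
Therefore $\Psi_4\le C$ and $\mathsf Y_4\le C$. Since $\mathcal Z$ spans all directions in the interior, (ii) is proved.

**Step 4: seven derivatives.** For $l\le7$, each product in $\mathsf R_l$ has $i+k\le9$, so one of its factors is now bounded. Hence $\mathsf R_l\le C(\mathsf F_l+\mathsf Y_l)$. Induction in (16) gives $\mathsf Y_7\le C(\mathsf Z_7+\mathsf F_7)$, and (11) becomes
$$|\mathcal Tg_\alpha|\le C(\Psi_7+\mathsf F_7)\qquad(1\le|\alpha|\le7).$$
Along each trajectory from $U\setminus\Gamma$, it follows that
$$\Psi_7(t)\le C+C\int_0^t\mathsf F_7(s,x(s))\,ds.$$

The trajectories preserve $dx\,dv$. Indeed, their vector field is divergence free, and reflection preserves the flux measure $|\hat v\cdot n|\,dv$ on the wall. Take the $L^2$ norm over initial points in the bounded set $U$. Minkowski's inequality and the bound on the momenta give
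$$\|\mathsf Z_7(t)\|_{L^2(dx\,d\xi)}\le C+C\sup_{s\le t}\|\mathsf F_7(s)\|_{L^2(\Omega)}\le C.$$

**Step 5: the sources.** We have $(\rho,j)=\int(1,\hat v)e^\sigma g\,d\xi$, and the components of $(1,\hat v)e^\sigma$ are coefficients. Every conormal field $X$ has a lift $\tilde X=X+\lambda(x,\xi)\cdot\nabla_\xi$ that is a smooth combination of fields in $\mathcal Z$. For $\chi z\partial_z$ take $D/2$. For $\chi X_i$, use any smooth lift of $X_i$ to $\Gamma$. The other conormal fields already belong to $\mathcal Z$.

For $x\in\Omega$ and $h$ compactly supported in $\xi$, integration by parts gives
$$X\int h\,d\xi=\int(\tilde X+\operatorname{div}_\xi\lambda)h\,d\xi.$$
Iterate this identity, and use (13) together with $\mathsf F_4+\mathsf Z_4\le C$. For $|\alpha|=l\le7$ we obtain
$$|X^\alpha(\rho,j)|\le C\Big(\mathsf F_l+\int_{|\xi|\le R}\mathsf Z_l\,d\xi\Big).$$
Steps 3 and 4 now give (iii). □

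**Proof of Theorem 2.** We first prove existence. The field $\bar F$ solves (2) with the smooth sources
$$\bar\rho=\operatorname{div}\bar E,\qquad\bar\jmath=\operatorname{curl}\bar B-\partial_t\bar E.$$
Let $f$ be any solution provided by Theorem 1. By (3) and item (i), the difference $(\rho-\bar\rho,\,j-\bar\jmath)$ has vanishing time derivatives up to order seven at $t=0$. Its extension by zero to $t<0$ is therefore $C^7$ for $x\in\Omega$. It satisfies the continuity equation. By item (iii), Lemma 4(b) applies to it and bounds the resulting field by $C_1T$. The constant $C_1$ depends only on $\Omega$ and the data.

Fix $T\le T_0$ with $C_0C_1T\le1$. For small $\epsilon>0$, we construct $(f^\epsilon,G^\epsilon)$ such that:

- $f^\epsilon$ is the solution from Theorem 1 for the field $\bar F+J_\epsilon G^\epsilon$;
- $G^\epsilon$ vanishes for $t\le0$ and solves (2) with sources $(\rho^\epsilon-\bar\rho,\,j^\epsilon-\bar\jmath)$.

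Suppose that $G^\epsilon$ is known up to time $t_1$, with $[G^\epsilon]_{t_1}\le C_1T$. This holds for $t_1=0$. By Lemma 4(a), $J_\epsilon G^\epsilon$ is then known and smooth up to $t_2=\min(t_1+\epsilon,T)$, and $[J_\epsilon G^\epsilon]_{t_2}\le1$. Theorem 1 extends $f^\epsilon$ to time $t_2$. Lemma 4(b) extends $G^\epsilon$, with $[G^\epsilon]_{t_2}\le C_1T$. After finitely many steps we reach $T$.

The fields $G^\epsilon$ are uniformly Lipschitz. By Theorem 1(i)–(ii), the functions $f^\epsilon$ have a common compact support and are uniformly $\frac12$-Hölder continuous up to the wall. In particular, they extend continuously to $\Gamma$. The derivatives of $f^\epsilon$ and $G^\epsilon$ up to order four are uniformly bounded for $x$ in compact subsets of $\Omega$.

Along a subsequence, $(f^\epsilon,G^\epsilon)$ therefore converges uniformly, and locally in $C^3$ for $x\in\Omega$, to a limit $(f,G)$. Lemma 4(a) shows that $J_\epsilon G^\epsilon\to G$ uniformly as well. Thus $f$ and $F=\bar F+G$ satisfy (1)–(2), the boundary conditions and the initial conditions. The bounds in Theorem 1(ii) pass to the limit. Since $z^{-1/2}$ is integrable, $(f,F)$ is a strong solution.

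We finally prove (4). Put $\delta f=\tilde f-f$ and $\delta F=\tilde F-F=(\delta E,\delta B)$. Then
$$\big(\partial_t+\hat v\cdot\nabla_x+(\tilde E+\hat v\times\tilde B)\cdot\nabla_v\big)\delta f=-(\delta E+\hat v\times\delta B)\cdot\nabla_vf.$$
The function $(\delta f)^2$ is continuous, compactly supported and in $W^{1,1}$, so Green's formula applies. The wall term vanishes because $(\delta f)^2$ is specular. Since $\nabla_vf$ is bounded and compactly supported,
$$\frac d{dt}\|\delta f\|_{L^2}^2\le C\|\delta f\|_{L^2}\|\delta F\|_{L^2}.$$
The condition $\delta E\times n=0$ and the bounded momenta give
$$\frac d{dt}\|\delta F\|_{L^2}^2=-2\int_\Omega\delta E\cdot\Big(\int\hat v\,\delta f\,dv\Big)dx\le C\|\delta f\|_{L^2}\|\delta F\|_{L^2}.$$
Gronwall's inequality yields (4). For equal initial data, it gives uniqueness. □
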